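\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=30mm]{geometry}

\def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\LL{\mathcal{L}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\lk}{lk}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{disc*}{Discussion}
\newtheorem*{discq*}{Discussion and Questions}

\title{The Rigidity of Random Grid Diagrams\\ and Quantum Money from Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A random $n\times n$ grid diagram defines a random knot or link. We show that if the diagram is drawn in a square with two holes, then with high probability its isotopy type determines it, up to exchanges of commuting rows and columns and a polylogarithmic number of bits. This gives the probability of a typical type to within a factor of $\exp(\log^C n)$.

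Random grid diagrams also underlie the quantum money scheme of Farhi, Gosset, Hassidim, Lutomirski and Shor (2010). We deduce that this money can be counterfeited in quasi-polynomial time. From almost every banknote, a forger can make any number of notes with the same serial number, each of which passes verification with all but negligible probability.
\end{abstract}

\section{Introduction}

In every model of random knots many diagrams represent the same knot, and the distribution on knot types is governed by the sizes of these fibers. We refer to~\cite{models} for an overview of the models. Even-Zohar, Hass, Linial and Nowik asked how many knots arise from a random permutation, and how likely each of them is. For petal diagrams they proved the following, by swapping arcs of adjacent heights and following the effect on linking numbers.

\begin{thm}[\cite{petaluma}]
A random petal diagram with $2n+1$ petals represents any given knot with probability at most $8/n^{1/10}$.
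\end{thm}

They pointed to grid diagrams as a next case, and Witte~\cite{witte} proved that these too are knotted \emph{with high probability}, that is, with probability tending to one. It is also known that there are $n^{\Theta(n)}$ knots of arc index or stick number at most~$n$; see~\cite{KR} and the work of Malyutin and Stupakov discussed there. Such results show that fibers are small, but do not say what is in them. Here we describe the typical fiber in the grid model almost exactly, after making two holes in the grid.

A \emph{grid diagram} of size $n$ is an oriented link diagram made of $n$ vertical edges, the \emph{columns}, and $n$ horizontal edges, the \emph{rows}, no two on a common line, with columns always passing over rows~\cite{cromwell}. We choose one uniformly, and place it in the unit square by using $n$ independent uniform numbers as the positions of the columns and $n$ more for the rows.

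Let $\Sigma$ be the square with small holes at $(\frac12,\frac13)$ and $(\frac12,\frac23)$. The diagram defines a link in the genus two handlebody $W=\Sigma\times[-1,1]$. The lines $x=0,\frac12,1$ and $y=0,\frac13,\frac23,1$ are called \emph{walls}. They bound two vertical and three horizontal \emph{strips}. Combinatorially, a \emph{diagram in $\Sigma$} is a grid diagram together with the number of columns or rows in each strip.

Two parallel edges \emph{commute} if their spans are disjoint, or if one span lies in the interior of the other. An \emph{exchange} switches two neighboring commuting edges in the same strip, and preserves the link in~$W$. It will be convenient never to move the leftmost column of any component. Let $\col(G)$ be the number of diagrams obtained from $G$ by exchanging columns, and $\row(G)$ the number obtained by exchanging rows. These obvious moves account for nearly all the probability of a typical type.

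\begin{thm}\label{distribution}
Let $G$ and $G'$ be independent random diagrams of size $n$ in $\Sigma$. There is a constant $C$ such that with high probability over $G$,
$$ e^{-\log^C n}\;\frac{\col(G)\row(G)}{n!^2} \;\leq\; P\left[G' \text{ is isotopic to } G \text{ in } W \;\middle|\; G\right] \;\leq\; e^{\log^C n}\;\frac{\col(G)\row(G)}{n!^2}\;. $$
The same holds if both diagrams are conditioned to be knots.
\end{thm}

Theorem~\ref{distribution} is proved in Section~\ref{rigid}. We show there that a simple invariant, the linking numbers of the lifts to the universal cover of $W$, determines a typical diagram up to exchanges and $\log^C n$ bits.

\medskip

The fibers of the grid model also matter in cryptography. In the public-key quantum money of Farhi, Gosset, Hassidim, Lutomirski and Shor~\cite{money}, a banknote is a superposition of the grid diagrams of size about $D$ that have a given Alexander polynomial, its serial number. Anyone can verify a note by testing its invariance under grid moves. Measuring a note reveals one random diagram, and the security of the scheme requires that it be hard to rebuild an invariant superposition from it.

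The scheme is one of the oldest candidates for public-key quantum money. Lutomirski~\cite{lutomirski} proved a black-box lower bound for counterfeiting in schemes of this kind, and the assumptions behind it are studied in~\cite{LMZ,SY}. We know of no earlier attack on typical banknotes in subexponential time.

\begin{thm}\label{forge}
There are a constant $C$ and a quantum algorithm with the following property. The algorithm measures one genuine banknote with security parameter $D$. With high probability it obtains a classical string from which it can prepare any number of independent notes with the same serial number, in either of two ways.
\begin{enumerate}
\itemsep0em
\item In polynomial time, a note that is accepted with probability at least $\exp(-\log^C D)$.
\item In time $\exp(\log^C D)$, a note that is accepted with probability at least $1-D^{-\log D}$.
\end{enumerate}
This holds for any polynomial number of verification rounds, and also if the mint uses only knots.
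\end{thm}

Farhi et al.\ require that efficient forgeries be accepted with only exponentially small probability, so the first part refutes their requirement for almost every note. The second part is a complete forgery in quasi-polynomial time. We do not obtain a complete forgery in polynomial time.

The links of the scheme lie in $S^3$, where there are no holes. In Section~\ref{cords} we add a bounded number of edges to a diagram, so that the Alexander polynomial is unchanged but the link type in $S^3$ remembers the holes. The superposition over exchanges then has a large overlap with the superposition over the whole link type. In Section~\ref{money} we use the verifier itself to turn the former into an acceptable note.

\medskip

Several ingredients are borrowed. Detecting the swap of two neighboring strands by a linking number is the starting point of~\cite{petaluma}. Linking numbers in covering spaces are classical, and are closely related to the first order invariants of Kirk and Livingston~\cite{KL} and Schneiderman~\cite{schneiderman}. Satellites were used to count knots of given arc index by Malyutin and Stupakov. Preparing superpositions by counting goes back to~\cite{GR,AT}, and a verifier was used as a forging tool against a different scheme in~\cite{BDG}. The main new step is the reconstruction of a diagram from its linking numbers, in which the part already recovered serves to probe the next part.

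Each of the following sections closes with remarks or open problems.

\section{Random Diagrams are Rigid}\label{rigid}

The lifts of the five strips to the universal cover of $\Sigma$ are called \emph{rooms}. Joining each vertical room to the horizontal rooms that it meets gives a tree, the universal cover of the graph $K_{2,3}$. For any two rooms over the same strip, exactly one element of $\pi_1(\Sigma)$ takes the first to the second. A lifted column lies in a vertical room and a lifted row in a horizontal room, so a lift of a component is a walk on the tree, with one step per edge.

A component is \emph{essential} if it is not freely homotopic to a multiple of a boundary curve of $\Sigma$, the zero multiple included. A lift of an essential component stays within bounded distance of the \emph{axis} of its stabilizer, a line in the tree. Two lifts $\lambda,\mu$ with different axes therefore cross finitely many times. Let $\lk(\lambda,\mu)$ be the sum of the signs of the crossings where $\lambda$ is above $\mu$. This sum is preserved by Reidemeister moves in $\Sigma$.

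The \emph{linking data} of a link in $W$ consist of the set of lifts of its essential components, the action of $\pi_1(\Sigma)$ on this set, the generator of each stabilizer given by the orientation, and the function $\lk$. We consider them up to equivariant bijection. They are an isotopy invariant.

\begin{thm}\label{families}
There is a set of \emph{typical} diagrams of size $n$ in $\Sigma$, of probability $1-o(1)$, with the following property. The typical diagrams with any given linking data can be divided into at most $Q=\exp(\log^C n)$ \emph{families}, such that each family $\mathcal F$ satisfies
$$ |\mathcal F| \;\leq\; \col(G)\row(G) \qquad\text{for every } G\in\mathcal F. $$
Typical diagrams have probability $1-o(1)$ also among the knots.
\end{thm}

Call two parallel edges \emph{blocked} if they do not commute, or lie in different strips, or one of them is the leftmost column of its component. The order of the blocked pairs generates a partial order on the columns and one on the rows. Their numbers of linear extensions are $\col(G)$ and $\row(G)$. Since leftmost columns do not move, we can name the edges by traveling along each component from its leftmost column, and so different orders give different diagrams.

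\begin{proof}[Proof of Theorem~\ref{distribution}]
Let $M$ be the number of grid diagrams of size $n$. Both for links and for knots, $M$ is within a factor $O(n)$ of $n!^2$. Each diagram in $\Sigma$ has probability at most $1/M$.

Consider an isotopy type of probability $p$. If a typical $G$ of this type has $\col(G)\row(G)<pM/Q^2$, then its family has probability less than $p/Q^2$. Summing over the at most $Q$ families that meet the type, and then over all types, such diagrams have probability at most $1/Q$. This proves the upper bound, after increasing $C$.

Column exchanges preserve probability. So with probability at least $1-1/n$, at least a $1/n$ fraction of the diagrams $G_1$ obtained from $G$ by column exchanges have $\row(G_1)\geq\row(G)$. Exchanging their rows gives at least $\col(G)\row(G)/n$ diagrams isotopic to $G$. There are $O(n^3)$ ways to distribute the edges among the strips, so with high probability each of these diagrams has probability at least $n^{-4}/M$.
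\end{proof}

The rest of the section proves Theorem~\ref{families}. We first establish four properties of a random diagram, and then compare two diagrams that have them. Put
$$ m=\lceil\log^2 n\rceil, \qquad L=10m^2, \qquad K=L^{40}, \qquad \varepsilon=L^{23}/n. $$
A random diagram has $O(\log n)$ components on average. We may therefore fix the lengths of the components and assume that there are at most $L$ of them. All estimates are uniform in this choice.

A component is \emph{long} if it has at least $L^2$ edges. Number the $2n$ edges along the components, starting each at a column, so that the long components occupy $1,\dots,N$. Then $N\geq 2n-L^3$. The notation $e\pm1$ is cyclic within a component. Edge $e$ has a \emph{coordinate} $z_e$, its abscissa if it is a column and its height if it is a row, and it runs from $z_{e-1}$ to $z_{e+1}$. Independent uniform coordinates produce the random diagram.

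The \emph{distance} between two parallel edges is the distance between their coordinates in $\R/\Z$. The \emph{length} $\ell_e$ is the distance between $e-1$ and $e+1$. Thus both the span of $e$ and its complement have measure at least $\ell_e$. On a long component, the \emph{window} of $e$ consists of $e-L,\dots,e+L$. Two edges are \emph{far} if their windows are disjoint. Far edges that do not commute \emph{interleave}: exactly one endpoint of each is in the span of the other.

\begin{lemma}\label{tree}
With high probability, the following hold for the long components.
\begin{enumerate}
\itemsep0em
\item No lift returns to a room after more than $m$ steps.
\item If far edges $e,f$ are lifted to a common room $R$, then the lifts through them share no room at distance $m$ or more from $R$.
\end{enumerate}
In this case every long component is essential, and its lifts stay within distance $m$ of their axes.
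\end{lemma}

\begin{proof}
Along fewer than $L^2$ consecutive edges, in either direction, a lift performs simple random walk on the tree. The probability of being in a given room after $t$ steps is $O(\rho^t)$ for some $\rho<1$. Hence with high probability there is no closed subwalk whose length is in $(m,2m]$. A closed walk of length $t\geq4$ in a tree contains a closed subwalk of length in $[t/2,t)$: split it at an intermediate return, or else delete its first and last steps. This proves the first claim. It follows that a subwalk between rooms at distance at most $m$ has fewer than $(m+1)^2$ steps.

If the second claim fails, the two lifts share a room at distance exactly $m$ from $R$, and both reach it inside the windows. The windows are independent, so this has total probability $O(n^2L^2\rho^m)=o(1)$.

By the first claim a lift is not closed, and its excursions from its axis last at most $m$ steps. If it had the axis of a boundary curve, that axis would be preserved by a translation of length four. A power of this translation would take the room of some edge to the room of a far edge, contrary to the second claim.
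\end{proof}

Write $[\,\cdot\,]$ for the indicator of an inequality. With a suitable sign convention,
\begin{equation}\label{formula}
\lk(\lambda,\mu) \;=\; \sum_{a,b}\big([z_{a-1}<z_b]-[z_{a+1}<z_b]\big)\big([z_{b-1}<z_a]-[z_{b+1}<z_a]\big),
\end{equation}
where $a$ is a column of $\lambda$ and $b$ is a row of $\mu$ in an adjacent room. As there are only two vertical strips, a term vanishes unless one of $b\pm1$ lies in the room of $a$.

Let $\gamma,\tau$ be the windows of far edges $e,f$, lifted to a common room. Write $\langle\gamma,\tau\rangle$ for the sum~\eqref{formula} restricted to $a$ and $b$ within $L/2$ steps of $e$ and $f$. By Lemma~\ref{tree} it equals the linking number of the two lifts. It depends only on the strips of the edges and on the comparisons between a coordinate of $\gamma$ and a parallel coordinate of $\tau$. Moreover, collecting the two terms that compare $z_e$ with $z_f$ gives the following.
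\begin{equation}\label{swap}
\text{If $e,f$ interleave, then reversing only their comparison changes $\langle\gamma,\tau\rangle$ by $\pm1$.}
\end{equation}

The reconstruction proceeds in \emph{stages} $k=K,2K,4K,\dots$, for as long as $k<N$. At stage $k$ we put
$$ \eta=L^{20}/k, \qquad \delta=20L^2\eta. $$
An edge is \emph{known} if its window lies among the first $k$ edges. It is \emph{solid} if all parallel edges in its window are at distance at least $L^{-6}$ from each other. An edge fails to be solid with probability $O(L^{-4})$.

The first $k$ edges contain $k/L^2$ disjoint runs of $4L+1$ consecutive edges, centered at columns or at rows as we wish, even after we discard the runs that meet a prescribed set of $O(L)$ edges. These runs will serve as independent trials.

\begin{lemma}\label{blockers}
With high probability, the following hold.
\begin{enumerate}
\itemsep0em
\item Every interval of length $L^{-10}$ contains the coordinates of a column and of a row that are solid and known at stage $K$.
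\item At every stage, for any parallel solid edges $e,f$ with $z_f-z_e>\eta$, there is a known edge $g$, far from both, that interleaves both and has $z_e<z_g<z_f$. The edges within $L/2+1$ steps of $g$ have length at least $L^{-7}$. Every edge other than $g$ in its window is at distance more than $2L^{-8}$ from all parallel edges in the windows of $e$ and $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from $L^{38}$ trials for each of $O(L^{10})$ intervals.

For the second, condition on the windows of $e$ and $f$, and let $A,B$ be their spans. Each of $A,A^c,B,B^c$ has measure at least $L^{-6}$. Hence either $A\cap B$ and $A^c\cap B^c$, or $A\cap B^c$ and $A^c\cap B$, both have measure at least $L^{-6}/2$. An edge with one endpoint in each of these two sets interleaves $e$ and $f$. The remaining conditions exclude a set of measure $O(L^{-7})$ for each endpoint, and fail for the other coordinates with probability $O(L^{-6})$. A trial therefore succeeds with probability at least $\eta L^{-13}$, and all trials fail with probability at most $\exp(-L^5)$. Take a union bound over $e,f$ and $k$.
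\end{proof}

The next lemma says that known edges can detect any substantial difference between two windows. We state it for columns. It holds for rows too, with the two axes and the two arguments of $\langle\cdot,\cdot\rangle$ interchanged.

Let $\gamma$ be the window of a column $e$. Let $\hat\gamma$ be any sequence of $2L+1$ numbers, each a coordinate of the diagram or a wall other than $1$. We regard $\hat\gamma$ as the coordinates of another window, with strips taken to be closed below and open above, and we assume that its center lies in the strip of $e$. Lift both centers to a room $R$. For $(x,y)\in R$ put
$$ s_a(y)=[z_{a-1}<y]-[z_{a+1}<y], \qquad F_\gamma(x,y)=\sum_{z_a<x}s_a(y), $$
where the sum is over the columns $a$ that lie in $R$ and within $L/2$ steps of the center. Define $F_{\hat\gamma}$ in the same way.

A \emph{witness} is a column $g$ in the strip of $e$, far from $e$, whose window $\tau$ has three properties. All edges of $\tau$ are known and solid. All coordinates of $\tau$ differ by more than $\eta$ from the parallel coordinates of $\hat\gamma$. Finally, $\langle\gamma,\tau\rangle\neq\langle\hat\gamma,\tau\rangle$ when $g$ is lifted to $R$.

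\begin{lemma}\label{witness}
With high probability, the following holds at every stage and for all $\gamma,\hat\gamma$. If there is no witness, then there are functions $u,v$ such that
$$ F_\gamma(x,y)-F_{\hat\gamma}(x,y) \;=\; u(x)+v(y) $$
outside a subset of $R$ of area at most $\delta$.
\end{lemma}

\begin{proof}
There are $\exp(O(L\log n))$ ways to choose the edges and walls that supply $\gamma$ and $\hat\gamma$. Fix one and condition on these coordinates. Together with the walls they cut $R$ into at most $5L^2$ rectangles. Call a rectangle large if its area is at least $4\eta$. The others have total area at most $\delta$. Suppose that $u$ and $v$ do not exist.

Consider a trial run with center $g$. Write $(x,y)=(z_g,z_{g+1})$, and let $\omega$ be its other coordinates. Suppose that $g+2$ is in the strip of $e$, which has probability at least $1/3$. As $(x,y)$ ranges over $R$, no edge except $g+1$ changes its room, and the row $g+1$ stays inside $R$. By~\eqref{formula}, this row contributes $F_\gamma(z_{g+2},y)-F_\gamma(x,y)$ to $\langle\gamma,\tau\rangle$. The row $g-1$ contributes a function of $x$, and the other rows contribute constants. Therefore
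$$ \langle\gamma,\tau\rangle-\langle\hat\gamma,\tau\rangle \;=\; F_{\hat\gamma}(x,y)-F_\gamma(x,y)+u_\omega(x)+v_\omega(y). $$
This function is constant on each rectangle, and by assumption it is nonzero on some large one. So some fixed large rectangle works for a set of $\omega$ of probability at least $1/(15L^2)$.

Both sides of this rectangle are at least $4\eta$, so its points at distance more than $\eta$ from its boundary have area at least $\eta$. Given such a point, the first two properties of a witness fail with probability $O(L^{-4})+O(L^2\eta)=O(L^{-4})$. Thus a trial produces a witness with probability at least $\eta/(20L^2)$. All trials fail with probability at most $\exp(-L^{16}/20)$, which is enough for the union bound.
\end{proof}

It remains to set aside the places where the diagram is nearly degenerate. Lift an edge $e$ of a long component, and consider all edges of this lift in the room of $e$. Let $g_1$ be the smallest gap among their coordinates and the parallel walls. Let $g_2$ be the smallest nonzero gap among their endpoints and the walls of the other direction. We call $e$ \emph{thin} at stage $k$ if $g_1g_2<100\delta$.

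A \emph{coincidence} is a pair of columns together with a pair of rows, such that the product of the two distances is at most $2\varepsilon$. Two parallel edges of long components form a \emph{bad pair} in either of two cases. They are not far, and the union of their windows contains a coincidence. Or they are far, and this union contains two coincidences that have different pairs of columns and different pairs of rows.

\begin{lemma}\label{few}
With high probability, the following hold.
\begin{enumerate}
\itemsep0em
\item There are at most $L^{30}$ pairs $(k,e)$ such that $e\leq 2k$ is thin at stage $k$.
\item There are at most $L^{56}$ bad pairs.
\item For every $z\in[0,1]$, at most $L^{25}$ edges $f$ satisfy $|z_f-z|\leq\varepsilon/\ell_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\geq1/n$, the product of two independent variables with bounded densities has absolute value below $t$ with probability $O(t\log n)$. Given Lemma~\ref{tree}, the gaps $g_1,g_2$ occur among the walls and the coordinates in the window of $e$. So each stage contributes $O(k\,L^4\delta\log n)=O(L^{26}\log n)$ to the expectation in the first claim.

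Distinct pairs of parallel edges have independent uniform distances, even if they share an edge. So the expected number of bad pairs is
$$ O\big(nL\cdot L^4\varepsilon\log n\big)+O\big(n^2L^8\varepsilon^2\log^2n\big) \;=\; O(L^{54}\log^2 n). $$
Markov's inequality gives the first two claims.

For the third, it suffices to bound the number of $f$ with $|z_f-z|\leq2\varepsilon/\ell_f$ when $z$ is a multiple of $1/n$. Its expectation is $O(L^{23}\log n)$. The edges split into five classes within which these events are independent, and Chernoff's bound applies to each class.
\end{proof}

We can now prove Theorem~\ref{families}. Suppose that two diagrams have the same linking data and agree on their first $k$ edges. Then Lemma~\ref{witness} forces them to agree on the next $k$ edges, except at thin places. The accuracy doubles at each stage, so that every stage has only polylogarithmically many thin places, and we can afford to list them.

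\begin{proof}[Proof of Theorem~\ref{families}]
A diagram is typical if it has at most $L$ components, and has a numbering and coordinates that satisfy the conclusions of Lemmas~\ref{tree}--\ref{few}. Fix such a choice for each typical diagram. For each value of the linking data fix a model, with a representative lift in each orbit and a base room on its axis. Identify the lifts of each typical diagram with those of its model.

The \emph{pattern} of a lift in a room lists its edges in that room by increasing coordinate. It records the strips of their predecessors and successors, and the relative order of the coordinates of their successors. The \emph{rank} of an edge is its position in this list. A pattern has at most $m+1$ entries.

Let $E$ consist of the edges of short components, the leftmost column of each component, the members of bad pairs, and the edges within $L$ steps of an edge that is thin at the last stage. Then $|E|\leq L^{60}$. The \emph{description} of a typical diagram is the following list.
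\begin{itemize}
\itemsep0em
\item The lengths of the components, the strips of the edges of short components, and the set $E$.
\item For each long component, its orbit in the model, and the room and rank of its first edge on the representative lift. We choose an occurrence of this edge within distance $2n+m$ of the base room, and number one period of the lift from there. The room is within distance $m$ of the axis, so there are $\exp(O(L))$ possibilities.
\item The strips of the first $K$ edges, and their coordinates rounded down to multiples of $1/n$.
\item For each stage $k$, the thin edges $e\leq2k$, with the patterns of their rooms and their rounded coordinates.
\end{itemize}
A description has $O(L^{61})$ bits. Let $G$ and $G'$ be typical diagrams with the same linking data and the same description. Primes refer to $G'$. We prove the following by induction, for $k=K,2K,\dots$ and finally for $k=N$.
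\begin{quote}
$(A_k)$\quad Every edge $e\leq k$ lies in the same room in $G$ and $G'$. If it has length at least $L^{-7}$ in either diagram, then $|z_e-z'_e|\leq L^{-8}$.
\end{quote}
The description gives $(A_K)$. Assume $(A_k)$ at a stage $k$.

\medskip\noindent
\emph{Step 1: known edges keep their order.} Let $e,f$ be parallel known edges, solid in $G$, with $z_f-z_e>\eta$. We claim that $z'_e<z'_f$. This is immediate from $(A_k)$ unless they lie in the same strip and $z_f-z_e\leq2L^{-8}$. In that case take $g$ from Lemma~\ref{blockers}, and lift $e$ and $g$ to a common room.

The resulting lifts correspond to each other in $G$ and $G'$, so they have the same linking number. Apart from the comparison of $e$ with $g$, every comparison in~\eqref{formula} involves coordinates more than $2L^{-8}$ apart, and is preserved by $(A_k)$. By~\eqref{swap}, $z'_e<z'_g$. Similarly $z'_g<z'_f$.

\medskip\noindent
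\emph{Step 2: a change of coordinates.} For any edge $a$ of $G'$, let $\hat z_a$ be the largest $z_e$, where $e$ is a known edge that is solid in $G$, lies in the strip of $a$, and has $z'_e\leq z'_a$. If there is none, let $\hat z_a$ be the lower wall of the strip. Then $\hat z_a$ is a nondecreasing function of $z'_a$, and lies in the same strip. By Step~1, for every known solid $e$ parallel to $a$,
\begin{equation}\label{hat}
|z_e-\hat z_a|>\eta \qquad\Longrightarrow\qquad \big(\,z_e<\hat z_a \iff z'_e<z'_a\,\big).
\end{equation}
The first $K$ edges move by at most $1/n$. Comparing $a$ with the edges given by the first part of Lemma~\ref{blockers}, we also get $|\hat z_a-z'_a|\leq L^{-9}$.

\medskip\noindent
\emph{Step 3: comparing a room.} Suppose that an edge $e\leq2k$ lies in the same room $R$ in both diagrams. We claim that the two patterns in $R$ agree. If $e$ is thin, this is part of the description. Otherwise it is thin in neither diagram. Say that $e$ is a column.

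Let $\gamma$ and $\gamma'$ be its windows in $G$ and $G'$, and let $\hat\gamma$ be $\gamma'$ with the coordinates $\hat z$. If $\tau$ were the window of a witness, then equality of the linking data and~\eqref{hat} would give
$$ \langle\gamma,\tau\rangle=\langle\gamma',\tau'\rangle=\langle\hat\gamma,\tau\rangle, $$
a contradiction. So by Lemma~\ref{witness}, $F_\gamma-F_{\hat\gamma}=u(x)+v(y)$ outside a set $Z$ of area at most $\delta$.

Let $a$ be a column of $\gamma$ in $R$, and put $r=5\delta/\ell_a$. Since $\ell_a\geq g_2$, we have $r\leq g_1/20$. On each side of $a$, within distance $r$, some vertical line meets $Z$ in measure at most $\ell_a/5$. Subtract the identities on these two lines. If no column of $\hat\gamma$ in $R$ lay between them, then $s_a$ would be constant outside a set of measure $2\ell_a/5$, which is impossible. So there is a column $a^*$ of $\hat\gamma$ in $R$ with
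\begin{equation}\label{close}
|\hat z_{a^*}-z_a|\;\leq\;5\delta/\ell_a .
\end{equation}
These neighborhoods are disjoint, so $\gamma'$ has at least as many columns in $R$ as $\gamma$. All our hypotheses are symmetric in $G$ and $G'$. Hence the two numbers are equal, and $a\mapsto a^*$ is an order-preserving bijection.

Now choose the two lines at distances between $g_1/20$ and $g_1/2$ from $a$, each meeting $Z$ in measure at most $g_2/45$. Only $a$ and $a^*$ lie between them. So $s_a$ and the corresponding function of $a^*$ differ by a constant outside a set of measure less than $g_2/20$. The function $s_a$ jumps up at the start of $a$ and down at its end, and these points are at least $g_2$ from each other and from the walls. It follows that $a^*$ starts and ends, in the coordinates $\hat z$, within $g_2/10$ of where $a$ does. The patterns therefore agree.

\medskip\noindent
\emph{Step 4: advancing along the link.} The first edge of each long component has the same room and rank in both diagrams. Suppose that this is true of $e$, and that $e+1\leq2k$. By Step~3 the patterns in the room of $e$ agree. So $e+1$ lies in the same room in both diagrams, and has the same position among the edges that enter this room from the room of $e$. By Step~3 again, the patterns in the new room agree, and so $e+1$ has the same rank.

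Thus all edges $e\leq\min(2k,N)$ have the same rooms and ranks, and $e^*=e$ whenever $e$ is not thin. If such an edge has $\ell_e\geq L^{-7}$, then~\eqref{close} and Step~2 give
$$ |z_e-z'_e|\;\leq\;5\delta L^7+L^{-9}\;\leq\; L^{-8}. $$
The same holds with $G$ and $G'$ interchanged, and thin edges move by at most $1/n$. This completes the induction.

From now on we use the coordinates $\hat z$ of the last stage, where $5\delta\leq\varepsilon$. All edges lie in the same strips in $G$ and $G'$. Every edge $a$ of a long component that is not thin satisfies $|\hat z_a-z_a|\leq\varepsilon/\ell_a$. So if two such parallel edges $a,b$ are ordered differently in the two diagrams, then
\begin{equation}\label{flip}
|z_a-z_b|\cdot\min(\ell_a,\ell_b)\;\leq\;2\varepsilon.
\end{equation}

\medskip\noindent
\emph{Step 5: the exact order.} We claim that parallel edges $e,f\notin E$ that do not commute in $G$ have the same order in $G'$. Suppose not. Say that they are columns and $\ell_e\leq\ell_f$. By~\eqref{flip}, the pairs $\{e,f\}$ and $\{e-1,e+1\}$ form a coincidence. If $e$ and $f$ are not far, they are a bad pair.

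If they are far, they interleave. Then one of $f\pm1$, call it $f^\circ$, lies in the shorter arc between $z_{e-1}$ and $z_{e+1}$. So $\{e,f\}$ also forms a coincidence with $\{e+1,f^\circ\}$. By~\eqref{swap}, some other parallel pair $a,b$, one from each window, changes its order too. By~\eqref{flip}, $\{a,b\}$ forms a coincidence with $\{c-1,c+1\}$ for some $c\in\{a,b\}$.

If $a,b$ are columns, this coincidence shares neither of its pairs with the one formed by $\{e,f\}$ and $\{e+1,f^\circ\}$. If they are rows, it shares neither with the one formed by $\{e,f\}$ and $\{e-1,e+1\}$. In every case $e,f$ is a bad pair, contrary to $e,f\notin E$.

\medskip\noindent
\emph{Step 6: the families.} Divide the typical diagrams with given linking data and description further, by specifying for each $e\in E$ the set of parallel edges with smaller coordinate. These parts are the families.

To count them, fix $G$ and let $G'$ vary. There are $O(n)$ possible values of $\hat z_e$. This value determines the order of $e$ and $f$ in $G'$, unless $f\in E$ or $|z_f-\hat z_e|\leq\varepsilon/\ell_f$. By Lemma~\ref{few} there are at most $2L^{60}$ such $f$. So each description gives $\exp(O(L^{120}))$ families.

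If $G$ and $G'$ are in the same family, then every blocked pair of $G$ has the same order in $G'$. So $G'$ is given by a linear extension of each of the two partial orders of $G$, and the family has at most $\col(G)\row(G)$ members.
\end{proof}

\begin{disc*} Two questions suggest themselves.
\begin{enumerate}
\item
Does Theorem~\ref{distribution} hold for isotopy in $S^3$? We expect so, but the proof needs the holes, which let us tell apart the linking numbers of different parts of one component.
\item
Is there an analogue in the Petaluma model? There the planar curve is fixed, so its lift is not a random walk and Lemma~\ref{tree} is not available.
\end{enumerate}
\end{disc*}

\section{Holes and Cords}\label{cords}

We now encode the two holes in the type of a link in $S^3$. The encoding must cost few edges, and must be invisible to the one-variable Alexander polynomial.

\begin{thm}\label{encode}
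There are a constant $s$ and a polynomial-time map $G\mapsto G^+$, from diagrams of size $n$ in $\Sigma$ to grid diagrams of size $n+s$, with the following properties.
\begin{enumerate}
\itemsep0em
\item $G^+$ has the same Alexander polynomial and the same number of components as $G$.
\item Exchanges in $G$ preserve the oriented link type of $G^+$ in $S^3$.
\item Given the numbers of edges in the strips, $G$ can be recovered from $G^+$ in polynomial time.
\item The diagrams $G$ for which $G^+$ has a given oriented link type have $O(n^{10})$ different linking data.
\end{enumerate}
\end{thm}

We use one special tangle. Draw the Borromean rings as three overlapping circles in a plane. A half turn about a suitable line in this plane preserves one ring, which meets the line twice, and interchanges the other two. The quotient of the exterior of the first ring is a ball $B$, in which the line gives a trivial two-string tangle $t$ and the other two rings give one circle $c$. One of these two rings lies entirely above the other and above the line. Hence $c$ is unknotted, and has total linking number zero with $t$, oriented as the line.

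Remove a neighborhood of $c$ and glue in a trefoil exterior, interchanging meridian and longitude. The result is a ball containing a tangle $T$. It has two useful properties.
\begin{itemize}
\item[$\blacktriangleright$]
Replacing $t$ by $T$ in an oriented link preserves the Alexander polynomial. Indeed, the neighborhood of $c$ lifts homeomorphically to the infinite cyclic cover. Each of its lifts is replaced by a homology solid torus in which the same boundary curve bounds, so by Mayer--Vietoris the Alexander module is unchanged.
\item[$\blacktriangleright$]
Regard $T$ as an orbifold with cone angle $\pi$ along its strings. It is the union of the trefoil exterior and an orbifold $Y$ that is doubly covered by the exterior of the Borromean rings. Thus $Y$ is hyperbolic, and $T$ is irreducible with incompressible boundary.
\end{itemize}
A \emph{cord} is an arc that meets a link only at its ends. A neighborhood of a cord is a ball containing a trivial tangle. We can identify it with $(B,t)$, respecting orientations, and replace it by $T$.

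\begin{proof}[Proof of Theorem~\ref{encode}]
The handlebody $W$ is the exterior of a planar $\theta$-curve. Its vertices $v_+,v_-$ lie above and below the square. Its edges $e_1,e_2$ pass through the holes, and $e_0$ passes outside the square. The meridians of the three edges are the three boundary curves of $\Sigma$.

Pull the leftmost column of $G$ out of the square to the left, and call it $c_3$. This gives a link $J$, isotopic to $G$ in the exterior of $\theta$. Now push $c_3$ by a finger move outside $W$, so that the link runs along a short piece of $e_1$ ending at $v_+$, then along $e_0$, and then along a short piece of $e_2$ starting at $v_-$. It should avoid the rest of $\theta$. The remaining parts $c_1\subset e_1$ and $c_2\subset e_2$ are cords of the new link, and so is the old segment $c_3$. Add two more disjoint cords $c_4,c_5$ outside $W$, so that along the link the ends of the five cords appear in the order
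$$ 4,\;3,\;5,\;4,\;1,\;5,\;2,\;1,\;2,\;3. $$
Replace neighborhoods $B_1,\dots,B_5$ of the cords by copies of $T$. This is the link of $G^+$. The first property follows.

Outside $W$ this link is a fixed tangle, independent of $G$. We draw it with a fixed number of new edges. Each passage through a hole is a corner, formed by a column along the wall $x=\frac12$, which passes over $G$, and a row along a horizontal wall, which passes under $G$. Everything else is drawn outside the square. Exchanges never cross a wall or move the leftmost column, so they remain isotopies of the new link. This gives the second and third properties.

\medskip
For the fourth, collapse each $B_i$ to a vertex. The resulting spatial graph contains $\theta$, through the vertices $1,2,5$, and disjointly from it $J$, through the vertices $3,4$. In the sequence above, the ends of $c_3$ and $c_4$ alternate, as do those of $c_4$ and $c_5$, of $c_5$ and $c_1$, and of $c_1$ and $c_2$. Consequently no vertex disconnects its component of the graph. Also, a sphere that avoids the balls $B_i$ and meets the link in at most two points has all five balls on one side.

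Let $U$ be the ball on the other side of such a sphere. It meets the link in some closed components and at most one arc. Delete the closed components, and replace the arc by an unknotted one. If the arc lies on $\theta$, it is unknotted already, because every edge of $\theta$ lies on an unknotted cycle. So $\theta$ is unchanged, and the deleted components were inessential. If the arc lies on $J$, then $U$ is a ball in the exterior of $\theta$, and the replacement does not affect linking numbers between distinct lifts. Thus the linking data of $J$ are unchanged.

By the prime decomposition theorem, after finitely many such steps every such $U$ is empty or contains just an unknotted arc. Let $\LL_0$ be the resulting link in $S^3$, and $J_0$ the resulting link in the exterior of $\theta$. Regard $(S^3,\LL_0)$ as an orbifold with cone angle $\pi$. The complement of the five balls is irreducible. Its boundary is incompressible, since a compressing disc would show that a vertex disconnects the graph. So the whole orbifold is irreducible, and the five copies of $Y$ have incompressible boundary in it.

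We now use two uniqueness theorems. First, the split and prime factors of an oriented link are determined by its type~\cite{hashizume}, and $\LL_0$ is one of the prime factors of $G^+$. Second, a compact irreducible orientable $3$-orbifold has a characteristic splitting along incompressible toric suborbifolds, unique up to isotopy~\cite{BS}. Every hyperbolic suborbifold with incompressible toric boundary is isotopic to one of its pieces. So the five copies of $Y$ are pieces of this splitting, and each determines its ball $B_i$.

The double branched cover of $G^+$ has a triangulation with $O(n^2)$ tetrahedra. Simplicial volume is additive along spheres and incompressible tori~\cite{gromov,soma}. Hence all the prime factors together have $O(n^2)$ pieces homeomorphic to $Y$. The link type of $G^+$ therefore leaves $O(n^{10})$ possibilities for $(S^3,\LL_0,B_1,\dots,B_5)$, up to orientation-preserving homeomorphism. After a bounded number of further choices, it determines the pair of subgraphs $(\theta,J_0)$, with the vertices and edges of $\theta$ labeled and $J_0$ oriented.

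Finally, an orientation-preserving homeomorphism of $S^3$ that preserves each vertex and edge of $\theta$ is isotopic to the identity on $W$. Indeed, on $\partial W$ it preserves the three meridians and the two pairs of pants between them, so it is a product of Dehn twists about the meridians. It preserves the zero framing of each of the three cycles of $\theta$, so any two of the three exponents sum to zero, and all vanish. A homeomorphism of a handlebody that is the identity on the boundary is isotopic to the identity. Thus each possibility determines the isotopy type of $J_0$ in $W$, and with it the linking data of $G$.
\end{proof}

\begin{disc*}
It is essential that $s$ is small. The diagrams $G^+$ form a fraction $n^{-O(1)}$ of all grid diagrams of their size, and the next section loses this factor. Tying a trefoil directly around the strands that encircle a hole would cost a number of edges linear in $n$.
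\end{disc*}

\section{Knot Money is Forgeable}\label{money}

We recall the scheme of~\cite{money}. It uses a probability distribution $\pi$ on grid diagrams of sizes $2,\dots,2D$. All diagrams of size $n$ have the same probability $\pi_n$, which is proportional to a positive integer $q(n)$. The probability of size $n$ is proportional, within a factor of two, to $\exp(-(n-D)^2/2D)$. We need only two consequences. The size is outside $[D/2,\,3D/2-s]$ with probability at most $e^{-cD}$ for some $c>0$. Inside this range, $\pi_n\leq D^{O(1)}\pi_{n+s}$.

The mint prepares $\sum_G\sqrt{\pi(G)}\,|G\rangle$ and measures the Alexander polynomial. The outcome $p$ is the serial number, and the remaining state is the banknote. A note is verified as follows.
\begin{itemize}
\itemsep0em
\item[$\blacktriangleright$]
Check that it encodes grid diagrams, and that their Alexander polynomial is $p$.
\item[$\blacktriangleright$]
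Check that their size lies in $[D/2,\,3D/2]$.
\item[$\blacktriangleright$]
Attach to each diagram of size $n$ a counter $i$, in uniform superposition over $1,\dots,q(n)$.
\item[$\blacktriangleright$]
Repeat polynomially many times the following test. Prepare a control register in uniform superposition. Use it to select a permutation of the pairs $(G,i)$, which changes $G$ by at most one grid move, and apply this permutation. Check that the control register is still in uniform superposition.
\end{itemize}
Let $V$ be the operator applied to the note when all checks succeed and, in addition, the counter is found in uniform superposition at the end. It is a contraction, and a state $\psi$ is accepted with probability at least $\|V\psi\|^2$.

For an oriented link type $\LL$, let $\pi(\LL)$ be its probability, and let
$$ |\LL\rangle \;=\; \sum_{G\in\LL}\sqrt{\pi(G)/\pi(\LL)}\;|G\rangle. $$
With the counter attached, this state is the uniform superposition over a set of pairs that is closed under all the permutations. So if $\LL$ has Alexander polynomial $p$, only the size check can disturb it. We get
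\begin{equation}\label{fixed}
\big\|V|\LL\rangle-|\LL\rangle\big\|\;\leq\;\zeta(\LL),
\end{equation}
where $\zeta(\LL)^2$ is the conditional probability, given $\LL$, that the size check fails. This is all that we use about the verifier.

\begin{proof}[Proof of Theorem~\ref{forge}]
The forger measures the note. Averaged over the randomness of the mint, the outcome is a diagram with distribution $\pi$, and its Alexander polynomial is the serial number. We may assume that its size $n$ lies in $[D/2,\,3D/2-s]$. The forger places it at random in the square with two holes, and obtains a random diagram $G$ in $\Sigma$. Let $\LL$ be the link type of $G^+$. By Theorem~\ref{encode} it has the right Alexander polynomial.

\medskip\noindent
\emph{Exchanges carry much of the link type.} Let $Q$ be the bound of Theorem~\ref{families} for size $2D$, where we take $C>1$. Call $G$ \emph{heavy} if
$$ \col(G)\row(G)\,\pi_{n+s}\;\geq\;\pi(\LL)/Q^2. $$
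Fix $n$ and $\LL$. By Theorems~\ref{families} and~\ref{encode}, the typical diagrams with $G^+\in\LL$ lie in $O(n^{10})\,Q$ families. If one of them is not heavy, then its family has probability at most
$$ \col(G)\row(G)\,\pi_n \;\leq\; D^{O(1)}\,\pi(\LL)/Q^2. $$
Summing over these families, and then over $\LL$ and $n$, gives $D^{O(1)}/Q=o(1)$. So $G$ is heavy with high probability.

Let $\mathcal C$ be the set of diagrams obtained from $G$ by column exchanges. A uniformly random member of $\mathcal C$ has the same distribution as $G$. So with high probability at least half of the members of $\mathcal C$ are heavy. They all give the same type $\LL$.

The types with $\zeta^2>e^{-cD/2}$ have total probability at most $e^{-cD/2}$. For each size and each distribution of edges among the strips, the map $G\mapsto G^+$ is injective and loses a factor $D^{O(1)}$ in probability. So with high probability $\zeta(\LL)^2\leq e^{-cD/2}$ as well.

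\medskip\noindent
\emph{A state with large overlap.} The number of linear extensions of a partial order on $n$ elements can be estimated in randomized polynomial time, within a factor $1\pm n^{-2}$ and with failure probability $2^{-n^2}$~\cite{DFK}. The forger fixes the random bits of this algorithm once. With high probability they work for all subsets of the column order of $G$, and of the row orders of all $G_1\in\mathcal C$, since there are at most $(n!+1)2^n$ of these. The diagram $G$ and these bits form the classical string of the theorem.

A linear extension can now be generated one element at a time, choosing each minimal element with probability proportional to the estimated number of completions. Every extension gets at least half of its uniform probability. The probabilities at each step are deterministic functions of the earlier choices. So they can be computed and uncomputed coherently, as in~\cite{GR,AT}, which prepares the superposition whose amplitudes are the square roots of the probabilities.

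The forger does this for the columns of $G$, obtaining a superposition over $G_1\in\mathcal C$. Controlled on $G_1$, it does the same for the rows, obtaining diagrams $G_2$. The two orders and the diagram $G_2^+$ can be computed from each other, so one can be replaced by the other. In polynomial time this produces a state $\phi$ with nonnegative amplitudes, in which each $G_2^+$ has amplitude at least $\big(4\col(G_1)\row(G_1)\big)^{-1/2}$. All these diagrams have type $\LL$, and $\col(G_1)=|\mathcal C|$. Therefore
$$ \langle\LL|\phi\rangle \;\geq\; \frac{1}{2|\mathcal C|}\sum_{G_1\in\mathcal C}\sqrt{\frac{\col(G_1)\row(G_1)\,\pi_{n+s}}{\pi(\LL)}} \;\geq\; \frac{1}{4Q}. $$

\medskip\noindent
\emph{Filtering by the verifier.} Since $V$ is a contraction,~\eqref{fixed} implies $\|V^*|\LL\rangle-|\LL\rangle\|\leq\sqrt{2\zeta(\LL)}$. Put $H=\lceil128\,Q^2D^{\log D}\rceil$. For large $D$ and every $j\leq H$,
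$$ \|V^j\phi\| \;\geq\; \big|\langle\LL|V^j|\phi\rangle\big| \;\geq\; \frac{1}{4Q}-j\sqrt{2\zeta(\LL)} \;\geq\; \frac{1}{8Q}. $$
The case $j=1$ shows that $\phi$ itself proves the first part of the theorem.

For the second part, the forger picks $j\in\{0,\dots,H-1\}$ uniformly, prepares $\phi$, and runs the verification $j$ times, including the final check of the counter. If every run succeeds it outputs the remaining state, and otherwise it starts again. Write $p_j=\|V^j\phi\|^2$. An attempt succeeds with probability at least $1/(64Q^2)$, so $64DQ^2$ attempts suffice except with probability $e^{-D}$. The output fails one more verification with probability at most
$$ \frac{\sum_{j<H}(p_j-p_{j+1})}{\sum_{j<H}p_j} \;\leq\; \frac{64\,Q^2}{H} \;\leq\; \tfrac12\,D^{-\log D}. $$
All gates can be implemented with exponentially small error at polynomial cost, and the total time is $\exp(\log^{O(1)}D)$. The procedure uses only the classical string, so it can be repeated at will.

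If the mint uses only knots, the same proof applies. Theorem~\ref{families} holds for knots, and $G^+$ is a knot whenever $G$ is.
\end{proof}

\begin{discq*} ~
\begin{enumerate}
\item
Can the complete forgery be done in polynomial time? Our proof gives a value of $C$ in the hundreds, which we have not tried to reduce, so it says nothing about practical sizes. A polynomial bound by this method would need a set of diagrams that can be prepared in superposition and carries a fraction $n^{-O(1)}$ of the link type. We do not expect exchanges alone to achieve this.
\item
The attack does not assume that the Markov chain of grid moves mixes rapidly. It is consistent with the black-box bound of~\cite{lutomirski}, because it uses the structure of the diagrams. The weakness that it exploits is that a random diagram is already close to being the only diagram of its link. Is there an efficiently preparable distribution on diagrams whose typical links have many essentially different diagrams of comparable weight?
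\item
The forged notes are supported on a link type that differs from the measured one. Could the genuine note itself be copied in quasi-polynomial time? A natural first step would be to prove Theorem~\ref{distribution} in $S^3$.
\end{enumerate}
\end{discq*}

\end{document}
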